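# A RANDOM LOOK-AHEAD MONTE CARLO ALGORITHM FOR PRICING SWING OPTIONS IN POLYNOMIAL TIME

Claude

*Autonomous unpublished manuscript*

A swing option gives its holder $k$ exercise rights to be spread over $T$ dates. The case $k=1$ is a Bermudan option. We show that such options can be priced, and exercised almost optimally, to accuracy $\varepsilon$ with $(T/\varepsilon)^c$ simulated transitions and arithmetic operations. The exponent $c$ is an absolute constant: it depends neither on $k$ nor on the dimension of the underlying Markov process. We assume only that the payoffs are bounded and that the process can be restarted from a given state. The algorithm looks ahead over a random number of dates and uses cheaper calls to itself to find the few dates at which a decision is in doubt. An entropy inequality controls the error caused by ending the look-ahead. The result extends to the control of a single stock with concave rewards.

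**1. Introduction.** Many contracts, especially in energy markets, let their holder act several times before expiry. In the simplest one there are $k$ rights, and at most one may be used on each of the dates $1,\dots,T$. If $f_t(X_t)$ is the discounted payoff at date $t$, the price is

$$V_0(k)=\sup \mathbf E\sum_{t=1}^T e_tf_t(X_t),\tag{1.1}$$

where the supremum runs over adapted $e_t\in\{0,1\}$ with $\sum_te_t\le k$. The Markov process $X_t$ typically has many components, so (1.1) is computed by simulation. The basic question is how many simulations are needed.

The usual approach estimates continuation values by regression [15, 18]. Egloff [11] introduced a look-ahead parameter which interpolates between these two methods. Egloff, Kohler and Todorovic [12] chose it from the data and drew fresh continuations from every sampled state. For $p$-smooth continuation values on $\mathbb R^d$ they obtained mean squared error of order $(\log n/n)^{2p/(2p+d)}$ from $n$ paths. This bound needs smoothness, its exponent deteriorates with $d$, and its constant depends on $T$. Random trees [4] and their multilevel versions [20] avoid the dimension, but their cost bounds are exponential in $T$. The weighted mesh of [2] requires transition densities.

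For $k=1$, Chen and Goldberg [8] proved that a simulator alone suffices for any fixed accuracy. Their cost is $\exp(O(\varepsilon^{-2}))\,T^{O(1/\varepsilon)}$. A related scheme for relative error under stronger oracles is given in [1]; its exponent also contains $1/\varepsilon$.

For several rights, regression and dual methods were developed in [3, 5, 16]. The extension of [8] in [7] is polynomial in $T$ only if both $k$ and $\varepsilon$ are fixed. The stochastic gradient method of Cetin, Chen and Goldberg [6] allows any $k$, but it attains error $\varepsilon T$ at a cost exponential in a power of $1/\varepsilon$; see also [19]. To our knowledge, no bound polynomial in both $T$ and $1/\varepsilon$ has been published, even for $k=1$.

In this paper we prove such a bound for all $k$ at once. From [12] we take the look-ahead and the fresh continuations, and we replace regression by recursion. The algorithm has three tolerances, and every recursive call relaxes one of them by much more than it tightens the others.

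Several ingredients are borrowed. The recursion for marginal values goes back to Derman, Lieberman and Ross [10]. We treat it as a monotone scheme for a conservation law, and the $\ell^1$ and entropy arguments follow that theory [9]. Recentering at a coarse solution is familiar from multilevel Monte Carlo [13] and variance-reduced value iteration [17]. Our rule for discarding exercise dates is related to Irle's forward improvement [14].

Section 2 introduces marginal continuation values. The algorithm is described in Section 3, and the main results are stated in Section 4. Section 5 treats storage contracts. All proofs are in Section 6.

**2. Discrete time multiple stopping and marginal continuation values.** Let $X_0=x_0,X_1,\dots,X_T$, $T\ge2$, be a Markov process on a standard Borel space, and let the payoffs $f_t$ take values in $[0,1]$. Path dependence is covered by including the history in the state. One unit of *cost* buys a draw of $X_{t+1}$ given $X_t=x$, an evaluation of a payoff, a uniform random number, or an elementary operation on real numbers.

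We write $\mathbf E_t$ for expectation given the state at time $t$, and $[u]_J$ for the point of the interval $J$ closest to $u$. The letter $C$ denotes absolute constants which may change from line to line.

Let $V_t(x,j)$ be the value of $j$ rights for the dates $t+1,\dots,T$, given $X_t=x$. The *marginal continuation value* is

$$q_t(x,j)=V_t(x,j)-V_t(x,j-1)\qquad(j\ge1),$$

and we put $q_t(x,j)=1$ for $j\le0$. Thus $V_0(k)=\sum_{j=1}^kq_0(x_0,j)$.

A *curve* is a nonincreasing function $a:\mathbb Z\to[0,1]$ which equals $1$ far to the left and $0$ far to the right. For $z\in[0,1]$ define

$$F_za(j)=\operatorname{med}\{z,a(j),a(j-1)\}=z+(a(j)-z)^+-(z-a(j-1))^+,\tag{2.1}$$

where med is the median. The map $F_z$ takes curves to curves, preserves order, and satisfies $a(j)\le F_za(j)\le a(j-1)$. Summing (2.1) over $j$ gives

$$\|F_za-F_za'\|_1=\|a-a'\|_1\qquad\text{if }a\ge a'.\tag{2.2}$$

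Dynamic programming gives $V_t(j)=\mathbf E_t[V_{t+1}(j)+(f_{t+1}-q_{t+1}(j))^+]$. Taking differences in $j$, we find by backward induction that the $q_t$ are curves and

$$q_T(j)=1_{\{j\le0\}},\qquad q_t=\mathbf E_t\,F_{f_{t+1}(X_{t+1})}\,q_{t+1}(X_{t+1},\cdot).\tag{2.3}$$

With $j\geq1$ rights left, it is optimal to exercise when $f_t(X_t)>q_t(X_t,j)$.

DEFINITION 2.1. A *majorant with excess at most $\beta$* is a measurable family of curves $A_t(x,\cdot)$ such that $A_T=q_T$,

$$s_t:=A_t-\mathbf E_tF_{f_{t+1}}A_{t+1}\ge0,$$

and $\|A_t(x,\cdot)-q_t(x,\cdot)\|_1\le\beta$ for all $t$ and $x$. *Minorants* are defined with $s_t\le0$.

A majorant satisfies $A\ge q$. Hence (2.2) gives

$$\|A_t-q_t\|_1=\mathbf E_t\sum_{u=t}^{T-1}\|s_u\|_1,\tag{2.4}$$

and the same identity holds for minorants.

The reflection $a_t(j)\mapsto1-a_t(T-t+1-j)$ turns (2.3) into the same recursion with payoffs $1-f_t$. It exchanges majorants and minorants.

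**3. A Monte Carlo algorithm for multiple stopping.** Let $\beta,\delta>0$ and let $w\ge0$ be an integer. To each triple $(\beta,\delta,w)$ we shall assign one majorant $A$ with excess at most $\beta$. It is used only in the analysis. An *upper query* with these parameters at $(t,x,j)$ asks for a number $\hat q$ such that

$$q_t(x,j+w)-\delta\le\hat q\le A_t(x,j-w)+\delta.\tag{3.1}$$

A *lower query* asks for $\hat q$ with $A^-_t(x,j+w)-\delta\le\hat q\le q_t(x,j-w)+\delta$, where $A^-$ is a minorant with excess at most $\beta$. By reflection, it is an upper query for the payoffs $1-f_t$.

Three kinds of upper query are *trivial*:

- If $\delta\ge1$, take $A=q$ and answer $0$.
- If $w\ge T$, take $A=q$ and answer $1_{\{j\le0\}}$.
- If $\beta\ge T$, take $A_t(j)=1_{\{j\le T-t\}}$ and answer this number.

For a nontrivial query, let

$$R_i=2^{11(6/5)^i}\quad(i\ge0),\qquad\text{so that}\qquad\sum_iR_i^{-1}<2^{-10},\qquad\prod_{l\le i}R_l\le R_i^6 .$$

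Let $I$ be the least index with $R_I\ge T/\delta$. For the *levels* $i=0,\dots,I$ put

$$B_i=R_i^3\delta,\quad W_i=\lceil R_i^3(w+1)\rceil,\quad p_i=R_i^{-26},\quad m_i=\max\{1,\lfloor wR_i^{-16}\rfloor\}.$$

Also put $m_{I+1}=1$, $\delta'=\delta/8$ and $w'=\lfloor w/4\rfloor$.

We now define an auxiliary recursion. Set $\tilde q_T=q_T$. For $t<T$ set $\tilde q_t(x,j)=\mathbf EY$, where $Y$ is generated as follows.

Draw $X_{t+1}=x'$ given $X_t=x$. Write $z=f_{t+1}(x')$, $\tilde q(\cdot)=\tilde q_{t+1}(x',\cdot)$, and

$$J_{I+1}=[0,1],\qquad J_i=[z-2B_i,z+2B_i]\cap[0,1].$$

We call $(t+1,x',j)$ a *node*. All queries below are made at date $t+1$ and state $x'$. For $i=I,I-1,\dots,0$, carry out the following steps until $Y$ is defined.

(a) Obtain three answers:

- $\hat q^{\,0}$ from the upper query $(\beta/R_i,B_i,w')$ at $j$;
- $\hat q^+$ from the upper query $(R_i^2\beta,\delta',w')$ at $j+w'$;
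- $\hat q^-$ from the lower query $(R_i^2\beta,\delta',w')$ at $j-w'$.

If $\hat q^{\,0}\le z-B_i$ or $\hat q^+\le z+2\delta'$, the node is *accepted* and
$$Y=[\min\{z,\tilde q(j-m_{i+1})\}]_{J_{i+1}}.$$
Otherwise, if $\hat q^{\,0}\ge z+B_i$ or $\hat q^-\ge z-2\delta'$, it is *rejected* and
$$Y=[\max\{z,\tilde q(j)\}]_{J_{i+1}}.$$
In the remaining case it is *undecided at level $i$*.

(b) With probability $1-m_{i+1}/m_i$ the node is *dropped* and $Y=[\tilde q(j)]_{J_i}$. Otherwise it is *open at level $i$*. In that case let $G_i$ be the answer to the upper query $(\beta/R_i,\delta',W_i)$ at $j-W_i-1$, projected onto $J_i$.

(c) With probability $p_i$ the look-ahead *ends* and $Y=G_i$. Otherwise go to the next level.

A node which survives level $0$ *branches*:
$$Y=[\operatorname{med}\{z,\tilde q(j),\tilde q(j-m_0)\}]_{J_0}.$$

The answer to the query is an estimate of $\tilde q_t(x,j)$ to within $\delta/2$. Proposition 6.5 constructs this estimate.

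The steps have distinct roles. Step (a) removes one of the two continuations in (2.1) wherever a cheaper query permits. Step (b) replaces many undecided dates by a few heavy ones. Step (c) ensures that a path contains on average at most $1/p_i$ nodes which are open at level $i$, whatever $T$ is. Every query made at level $i$ has a product $\beta\delta(w+1)$ which is at least $R_i^2/32\ge R_i$ times the original one.

REMARK 3.1. Each random subroutine in this paper must return a number in an interval determined by its input. If it succeeds with probability $2/3$, the median of $C\log(2/\gamma)$ runs fails with probability at most $\gamma$. Its *ideal version* is obtained by conditioning on success.

We define and analyze all objects, including $\tilde q$, by means of ideal versions with fresh randomness at each call. A real run can be coupled with an ideal run until the first failure, whose probability we control by a union bound. Sample sizes are fixed in advance, so cost bounds hold in every run.

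**4. Main theoretical results.**

THEOREM 4.1. *There are an absolute constant $c$ and a randomized algorithm with the following property. For every Markov process, all payoffs with values in $[0,1]$, all $\varepsilon,\gamma\in(0,1)$ and all $t,x,j$, the algorithm returns $\hat q$ with*

$$\mathbf P\{|\hat q-q_t(x,j)|>\varepsilon\}\le\gamma$$

*at cost at most $(T/\varepsilon)^c\log(2/\gamma)$.*

COROLLARY 4.2. *There is an absolute constant $c$ such that, for every $k\le T$:*

(i) *the price $V_0(k)$ can be computed to within $\varepsilon$, with probability at least $1-\gamma$, at cost $(T/\varepsilon)^c\log(2/\gamma)$;*

(ii) *there is a randomized exercise rule with expected payoff at least $V_0(k)-\varepsilon$ whose decisions cost at most $(T/\varepsilon)^c$ in total.*

REMARK 4.3. Boundedness can be replaced by $f_t\ge0$ and $\mathbf Ef_t(X_t)^2\le M$, where $M\ge1$. Truncation at $TM/\varepsilon$ changes the payoff of every rule by at most $\varepsilon$ in expectation. Hence Corollary 4.2 holds with $TM/\varepsilon$ in place of $T/\varepsilon$. This covers basket, max-call and strangle payoffs in multi-asset Black–Scholes models. The dimension then enters only through $M$ and the unit of cost.

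REMARK 4.4. The exponent produced by our proof is extremely large. The theorem shows that the problem has polynomial complexity, but the algorithm is not a practical competitor of regression methods. We do not determine the optimal exponent.

**5. Application to storage contracts.** Consider a stock $y_t=y_{t-1}-u_t$ with known $y_0$. The controller observes $X_t$, chooses

$$u_t\in[\underline u_t(X_t),\overline u_t(X_t)]\subset[-1,1],$$

and earns $g_t(X_t,u_t)+h_t(X_t,y_t)$. We assume that $g_t$ and $h_t$ are concave and $1$-Lipschitz in their second argument, and that $|g_t(x,0)|,|h_t(x,y_0)|\le1$. Evaluating any of these data costs one unit.

Random inflow or demand is represented by shifting the control interval, and its law is arbitrary. If $u_t=0$ is always allowed, we may also impose a constraint $y_t\in K$, where $K$ is a closed interval containing $y_0$. The model includes swing contracts with variable volumes, gas storage and capacitated inventory control with backlogging.

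THEOREM 5.1. *Both statements of Corollary 4.2 hold for this control problem, with another absolute constant $c$.*

**6. Proofs.** We first show that $\tilde q$ satisfies (3.1) with $\delta/2$ in place of $\delta$ (Lemmas 6.1 and 6.2). We then show that $\tilde q$ can be evaluated with few queries (Lemma 6.3, Propositions 6.4 and 6.5).

LEMMA 6.1. *Let $A^+$ be a majorant and $A^-$ a minorant, both with excess at most $\beta$, and let $\eta>0$. Call $(t,x)$ doubtful if*

$$A^-_t(x,j)+\eta\le f_t(x)\le A^+_t(x,j)-\eta\qquad\text{for some }j.$$

*From any starting point, the expected number of later doubtful dates is at most $2\beta/\eta$.*

PROOF. Let $\phi(d)=(d-\eta)^+$. For curves $a\ge a'$ we claim that

$$\sum_j\phi(a(j)-a'(j))-\sum_j\phi(F_za(j)-F_za'(j))\ge0,\tag{6.1}$$

and that the left side is at least $\eta$ if $a'(j_*)+\eta\le z\le a(j_*)-\eta$ for some $j_*$.

Put $\alpha=(a-z)^+-(a'-z)^+$ and $\alpha'=(z-a')^+-(z-a)^+$. Both are nonnegative, and

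$$a(j)-a'(j)=\alpha(j)+\alpha'(j),\qquad F_za(j)-F_za'(j)=\alpha(j)+\alpha'(j-1).$$

The function $\chi(u,v)=\phi(u+v)-\phi(u)-\phi(v)$ is nondecreasing in $v\ge0$. It vanishes if $u=0$ or $v=0$, and equals $\min\{v,\eta\}$ if $u\ge\eta$. The left side of (6.1) is

$$\sum_j\bigl[\chi(\alpha(j),\alpha'(j))-\chi(\alpha(j),\alpha'(j-1))\bigr].$$

If $\alpha(j)>0$, then $a(j-1)\ge a(j)>z$, so $\alpha'(j-1)\le\alpha'(j)$. Hence every term is nonnegative.

For $j\le j_*$ we have $\alpha'(j)=(z-a'(j))^+$, and $\alpha(j)\ge\eta$ whenever $\alpha'(j)>0$. These terms therefore telescope to $\min\{\alpha'(j_*),\eta\}=\eta$. This proves the claim.

Now let $\Phi_t=\sum_j\phi(A^+_t(j)-A^-_t(j))$, and let $s^\pm$ be as in Definition 2.1. Since $\phi$ is convex and $1$-Lipschitz,

$$\Phi_t\le\mathbf E_t\bigl[\Phi_{t+1}-\eta1_{\{(t+1,X_{t+1})\text{ doubtful}\}}\bigr]+\|s^+_t\|_1+\|s^-_t\|_1.$$

Sum over $t$ and use $\Phi_t\ge0$, $\Phi_T=0$ and (2.4). □

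LEMMA 6.2. *Suppose that the queries in steps (a) and (b) are answered correctly. Then there is a majorant $A$ with excess at most $\beta$ such that, for all $t,x,j$,*

$$q_t(x,j+w)-\delta/2\le\tilde q_t(x,j)\le A_t(x,j-w)+\delta/2.$$

PROOF. *The majorant.* Let $\mathcal D_i$ be the set of doubtful points for $\eta=\delta'$ and the majorant and minorant with parameters $(R_i^2\beta,\delta',w')$. Put $L_i=2W_i+1$. For a curve $a$ define

$$\mathcal R_ia(j)=[a(j-L_i)]_{J_i}-[a(j)]_{J_i}\ge0 .$$

Since $u-[u]_{J_i}$ is nondecreasing in $u$, the function $a+\mathcal R_ia$ is a curve. By telescoping, $\|\mathcal R_ia\|_1\le4B_iL_i$.

Let $A^{(r)}$ run over the majorants of the $2(I+1)$ upper queries whose first parameter is some $\beta/R_i$. Put $A_T=q_T$. With $a=F_zA_{t+1}(X_{t+1},\cdot)$ and $z=f_{t+1}(X_{t+1})$, define

$$A_t=\max\Bigl\{\mathbf E_t\Bigl[a+\sum_i\frac{p_i}{m_i}1_{\mathcal D_i}(t+1,X_{t+1})\,\mathcal R_ia\Bigr],\ \max_rA^{(r)}_t\Bigr\}.\tag{6.2}$$

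This is a curve because $\sum_ip_i/m_i\le1$. Since $A_{t+1}\ge A^{(r)}_{t+1}$,

$$0\le s_t\le\sum_rs^{(r)}_t+\mathbf E_t\sum_i\frac{p_i}{m_i}1_{\mathcal D_i}\mathcal R_ia .$$

We have $m_i\ge(w+1)R_i^{-16}/4$ and $L_i\le5R_i^3(w+1)$. By (2.4) and Lemma 6.1, the excess of $A$ is at most

$$\sum_i\Bigl(\frac{2\beta}{R_i}+\frac{4R_i^{-10}}{w+1}\cdot\frac{16R_i^2\beta}{\delta}\cdot20R_i^6\delta(w+1)\Bigr)\le\sum_i\frac{3\beta}{R_i}\le\beta .$$

*What the tests show.* Fix a node and write $q$, $A$ for the curves at $(t+1,x')$. The definitions of the queries give:

$$\begin{aligned}\text{accepted}&\ \Rightarrow\ q(j+2w')\le z+3\delta',\\ \text{rejected}&\ \Rightarrow\ A(j-2w')\ge z-3\delta',\\ \text{undecided at level }i&\ \Rightarrow\ q(j+w')\le z+2B_i,\ \ A(j-w')\ge z-2B_i .\end{aligned}\tag{6.3}$$

An undecided node also lies in $\mathcal D_i$, and its outcome $Y$ lies in $J_i$. Given $x'$, the look-ahead therefore ends at level $i$ with probability at most $1_{\mathcal D_i}\,p_i/m_i$. Finally,

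$$[q(j-1)]_{J_i}-\delta'\le G_i\le[A(j-L_i)]_{J_i}+\delta'.\tag{6.4}$$

*Accounting for the subsampling.* Let $\mathcal I=\{i:m_i>1\}$ and $w_i=w/R_i$. Consider vectors $n=(n_i)_{i\in\mathcal I}$ with $|n_i|\le2w_i$, and put

$$\Psi(n)=\sum_{i\in\mathcal I}\frac{4B_i}{w_i^2}\Bigl(n_i^2+\frac{m_i^2}{p_i}\Bigr).$$

Then $\sum_i|n_i|\le w/2$ and $\Psi(0)\le4\delta\sum_iR_i^{-1}\le\delta'$.

To *charge* a node, we update $n$ as the node passes through the levels. Suppose it is undecided at level $i\in\mathcal I$. If $|n_i|>w_i$, we *halt* the updating; note that then $\Psi\ge4B_i$. Otherwise we add $\xi_i$ to $n_i$, where $\xi_i=m_i-m_{i+1}$ if the node becomes open and $\xi_i=-m_{i+1}$ if it is dropped. Since $m_i\le w_i$, the bound $|n_i|\le2w_i$ is preserved. Let $n'$ be the final vector. For an uncharged node put $n'=n$.

The increment $\xi_i$ has mean zero and variance at most $m_im_{i+1}$. The look-ahead ends at this level with conditional probability $p_im_{i+1}/m_i$, and $\Psi\ge4B_im_i^2/(p_iw_i^2)$ always. The mass lost by ending thus compensates the variance. If $\mathcal E$ is the event that the look-ahead ends without a previous halt, then

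$$\mathbf E[\Psi(n')1_{\mathcal E^c}]\le\Psi(n).\tag{6.5}$$

For a charged node which neither halts nor ends, put $M=1+\sum_i\xi_i$. Then $M=m_{i+1}$ if the node is accepted or rejected at level $i$, $M=0$ if it is dropped, and $M=m_0$ if it branches.

We prove by backward induction that

$$\tilde q_t(x,j)\le A_t(x,j')+3\delta'+\Psi(n)\qquad\text{if }j-j'\ge w-\textstyle\sum_in_i,\tag{6.6}$$

$$\tilde q_t(x,j)\ge q_t(x,j')-3\delta'-\Psi(n)\qquad\text{if }j'-j\ge w+\textstyle\sum_in_i.\tag{6.7}$$

The lemma is the case $n=0$. In both inequalities $|j-j'|\ge w/2\ge2w'$, and both are clear for $t=T$.

*Proof of* (6.6). Let $a=F_zA\ge A$. By (6.3), every interval onto which $Y$ is projected has left endpoint at most $a(j')$. Hence, on $\mathcal E$, (6.4) gives $Y\le a(j')+\mathcal R_ia(j')+\delta'$, where $i$ is the level at which the look-ahead ends. We claim that on $\mathcal E^c$

$$Y\le a(j')+3\delta'+\Psi(n').\tag{6.8}$$

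If $z\le a(j')$, we do not charge the node. Before projection, $Y$ is at most $\max\{z,\tilde q(j)\}$, and the induction hypothesis gives (6.8).

If $z>a(j')$, then $a(j')=A(j'-1)$, and we charge the node. After a halt at level $i$ we have $Y\le a(j')+4B_i$, which implies (6.8). Without a halt, the induction hypothesis for $j'-1$ and $n'$ bounds $\tilde q(j'')$ by the right side of (6.8) for every $j''\ge j-M$. Before projection, $Y$ is at most one of these values unless the node is rejected. In that case it may also equal $z$, and $z\le a(j')+3\delta'$ by (6.3).

This proves (6.8). Taking expectations and using (6.5) and (6.2) gives (6.6).

*Proof of* (6.7). Let $u=F_zq$, so that $u(j')\le\max\{z,q(j')\}$. By (6.3), every interval onto which $Y$ is projected has right endpoint at least $u(j')$. On $\mathcal E$, (6.4) and $u(j')\le q(j-1)$ give $Y\ge u(j')-\delta'$. We claim that $Y\ge u(j')-3\delta'-\Psi(n')$ on $\mathcal E^c$.

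If $z<u(j')$, then $u(j')=q(j')$, and we do not charge the node. The induction hypothesis applies to $\tilde q(j'')$ for every $j''\le j$. Before projection, $Y$ is at least one of these values unless the node is accepted. In that case it may also equal $z$, and $z\ge q(j')-3\delta'$.

If $z\ge u(j')$, we charge the node. After a halt at level $i$ we have $Y\ge u(j')-4B_i$. Without a halt, $Y\ge\min\{z,\tilde q(j-M)\}$. Apply the induction hypothesis for $j'-1$ and $n'$, and use $q(j'-1)\ge u(j')$.

The claim follows, and (6.5) and (2.3) give (6.7). □

Except at branching nodes, the auxiliary recursion consists of expectations and projections. We study such recursions abstractly.

A *barrier chain* is a Markov chain which reaches a terminal state after a bounded number of steps. Each state carries a known interval $[b^-,b^+]$. Each terminal state has a value $v$ in its interval, which may be unknown. Each other state carries a known number $r$, and its value is

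$$v_t=[\bar v_t]_{[b_t^-,b_t^+]},\qquad\bar v_t=r_t+\mathbf E_tv_{t+1}.$$

Here $t$ counts steps of the chain.

The chain has *width* $B$ if all intervals lie in $[-B,B]$. It has *length* $N\ge1$ if the expected number of remaining steps is at most $N$ from every state. A *guide of accuracy $B$* is a procedure which, given a state, returns $h$ with $|h-v|\le B$.

LEMMA 6.3. *Let $\Gamma$ be a barrier chain of width $B^*$ and length $N$, with a guide of accuracy $B$, and let $0<\eta\le B$. There is a barrier chain $\Gamma'$ of width $B$ and length $C(B/\eta)^4N^{3/4}$ with the following properties.*

(i) *Every state of $\Gamma'$ is either an exit, that is, a terminal state of known value $0$, or is labelled by a state $\sigma$ of $\Gamma$ and a known offset $h$. In the latter case $|h+v'-v(\sigma)|\le\eta$.*

(ii) *If $\sigma$ is terminal, so is the labelled state. Its value is exactly $v(\sigma)-h$, and its interval is contained in that of $\sigma$ shifted by $-h$.*

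(iii) *A state with prescribed $\sigma$, or a step of $\Gamma'$, can be generated with failure probability $\gamma$ from*
$$\bigl((N+(B+B^*)/\eta)\log(3/\gamma)\bigr)^C$$
*steps of $\Gamma$, calls of the guide and elementary operations.*

PROOF. Scale so that $B=1$. It suffices to obtain an error $O(\eta)$ when $\eta\le1/40$.

*Step 1: recentering.* Attach to each state an answer $h$ of the guide. Replace its interval by $[b^--h,b^+-h]\cap[-1,1]$, and $r$ by $r-h+\mathbf E_th_{t+1}$. The new chain has values $v-h$.

Estimate the new $r$ by Monte Carlo to within $\eta/N$. This changes the values by at most $\eta$. Then project $r$ onto $[-2,2]$, which does not change them. From now on we work with this chain. It satisfies $|v|\le1$, $|\bar v|\le3$ and $\pi_t:=|v_t-\bar v_t|\le4$.

*Step 2: selection.* Let $\ell=\lceil N^{1/4}\rceil$ and add to the state a step counter modulo $\ell$. Terminal states and states with counter zero are called *anchors*. They divide a path into blocks.

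For a nonterminal state at step $t$, let $e>t$ be the time of the next anchor, and put

$$d_t=\mathbf E_t\sum_{u=t}^{e-1}r_u,\qquad D_t=\mathbf E_t\sum_{u=t}^{e-1}(|d_u|-2)^+ .$$

While arguing within a block we use the convention $d_e=0$. Mark each state with Monte Carlo estimates $\hat d$ and $\hat D$ of accuracy $\eta$. Call it *bad* if $\hat D\ge2\eta$ and *good* otherwise. Put

$$y^-=\eta\lfloor(b^--\hat d)/\eta\rfloor,\qquad y^+=\eta\lceil(b^+-\hat d)/\eta\rceil .$$

Then $y^-\le y^+$ and

$$y^--\eta\le b^--d\le y^-+2\eta,\qquad y^+-2\eta\le b^+-d\le y^++\eta .\tag{6.9}$$

At a good state $D\le3\eta$ and $|y^\pm|\le4$.

Say that the level $y$ is *renewed* after $t$ if some $u\in(t,e)$ has $y^-_u\ge y$ and no step between $t$ and $u$ has $y^+\le y-5\eta$. The lower barrier at $t$ is renewed if the level $y_t^-$ is. Renewal of the upper barrier is defined symmetrically. Let $\rho_t^\pm$ be the conditional probabilities that the barriers are not renewed.

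We *keep* all anchors and all bad states. At any other state we simulate $K=\lceil1/\eta\rceil$ independent marked continuations, and keep the state if some barrier is not renewed in one of them. The probability $\kappa_t$ of keeping such a state satisfies

$$1-(1-\rho_t^\pm)^K\le\kappa_t\le K(\rho_t^-+\rho_t^+).\tag{6.10}$$

*Step 3: few states are kept.* Let $\Pi=\sum_{u=t}^{e-1}\pi_u$. We show that

$$\mathbf E_t\sum_{u=t}^{e-1}\kappa_u\le C\eta^{-3}(1+\ell^2\,\mathbf E_t\Pi).\tag{6.11}$$

On $[t,e]$, the process $v-d$ is a martingale plus a predictable process of total variation $\Pi$, and it ends in $[-1,1]$. Hence $|d_u|\le2+\mathbf E_u\Pi$ and $D_u\le\ell\,\mathbf E_u\Pi$. A bad state has $D_u\ge\eta$. So the expected number of bad states is at most $\ell^2\mathbf E_t\Pi/\eta$.

Fix $y\in\eta\mathbb Z$ with $|y|\le4$. Consider the steps with $y^-_u=y$ at which the lower barrier is not renewed on the actual path. Between two of them there is a step with $y^+\le y-5\eta$. By (6.9), $v-d$ then falls from at least $y-\eta$ to at most $y-4\eta$.

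Doob's crossing argument bounds the expected number of such falls by $(6+\mathbf E_t\Pi)/(3\eta)$. There are $O(1/\eta)$ levels $y$. Therefore the expected sum of $\rho_u^-$ over good states is at most $C\eta^{-2}(1+\mathbf E_t\Pi)$. The same holds for $\rho^+_u$, and (6.10) gives (6.11).

*Step 4: exits.* Put $p=\eta^4N^{-3/4}$, so that $p\ell\le\eta$. Turn each kept nonterminal state, other than the starting state, into an exit with probability $p$. Let $v^p$ be the resulting values.

If $\pi_t>0$, then $\bar v_t$ lies at distance $\pi_t$ from the interval. Since $|\bar v^p_t-\bar v_t|\le2$, projection reduces this difference by a factor at most $1-\pi_t/4$. It follows that

$$|\bar v^p_t-\bar v_t|\le p\,\mathbf E_t\sum_{u>t}\kappa_u\prod_{t<u'<u}(1-\pi_{u'}/4),$$

where the sum runs over nonterminal states.

Let $H_n$ be the product at the start of the $n$th block, and let $\Pi_n$ be the sum of the $\pi_u$ in that block. Then $H_{n+1}\le H_n(1-\Pi_n/(4\ell))$, so $\sum_nH_n\Pi_n\le4\ell$. The expected number of blocks is at most $N/\ell+2$. By (6.11),

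$$|\bar v_t^p-\bar v_t|\le Cp\,\eta^{-3}(N/\ell+\ell^3)\le C\eta .$$

*Step 5: removing barriers.* Let $v'$ be the values obtained if, in addition, the projection is omitted at all states which are not kept. We prove by backward induction that $|\bar v'-\bar v^p|\le40\eta$.

By symmetry, it suffices to show the following at a marked state where this bound is known: the mean of $v'_t-v^p_t$ over the decisions to keep and to exit is at least $-40\eta$. If $\bar v^p_t\ge b^-_t$, this is immediate. Otherwise a loss occurs only when the state is not kept. So we must show, for a good state which is not an anchor, that

$$(1-\kappa_t)(b^-_t-\bar v'_t)^+\le40\eta .\tag{6.12}$$

Put $y=y^-_t$. Let $\zeta\ge t$ be the first step at which one of the following happens:

- an exit;
- a *success*: a kept state before $e$ with $y^-\ge y$;
- a *failure*: the anchor $e$, or a state with $y^+\le y-5\eta$.

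Let $g_u=(y-7\eta+d_u-v'_u)^+$. Before $\zeta$, all upper barriers of $v'-d$ are at least $y-7\eta$ by (6.9). Hence $g$ is a submartingale up to $\zeta$.

At a success, $g_\zeta=0$. At an exit or a failure, the induction hypothesis gives $v'_\zeta\ge-4$, so $g_\zeta\le10+(|d_\zeta|-2)^+$. An exit has probability at most $p\ell\le\eta$.

A failure has probability at most $1/K$. To see this, use backward induction over the states with $y^-\ge y$. At such a state let $\rho$ be the probability that the level $y$ is not renewed. Then $\rho\le\rho^-$, so the probability of failing from there is at most

$$(1-\rho)^K(\rho+1/K)\le e^{-K\rho}(1+K\rho)/K\le1/K .$$

Consequently,

$$(1-\kappa_t)(y-7\eta+d_t-\bar v'_t)^+\le20\eta+D_t\le23\eta .$$

Since $b^-_t-d_t\le y+2\eta$, this proves (6.12).

*Step 6: merging.* Let $\Gamma'$ be the chain observed at kept states. A state with prescribed $\sigma$ is generated with counter zero. Each step of $\Gamma'$ terminates with probability at least $p$, so its length is at most $1/p$.

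Its number $r$ should be the expected sum of the old numbers up to the next kept state, a sum of at most $\ell$ terms. We estimate it to within $p\eta$, which adds an error of at most $\eta$. Properties (i) and (ii) follow.

All estimates are averages of bounded variables, nested to a fixed depth. Hoeffding's inequality therefore gives (iii). □

PROPOSITION 6.4. *There is an absolute constant $c_0$ with the following property. For a barrier chain of width $B^*$ and length $N$ with known terminal values, the value of any state can be computed to within $\delta<B^*$, with probability at least $2/3$, using $(2NB^*/\delta)^{c_0}$ steps and operations.*

PROOF. Put $\Lambda=2NB^*/\delta$. If the requested accuracy is $B^*$ or more, the answer $0$ is correct. We argue by induction over $\lceil\log_2\Lambda\rceil$.

Let $I$ be the least index with $R_I\ge\Lambda$, and let $\Gamma_{I+1}$ be the given chain. For $i=I,\dots,0$, obtain $\Gamma_i$ from $\Gamma_{i+1}$ by Lemma 6.3 with $B=2R_i\delta$ and $\eta=\delta/R_i$.

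The guide follows the labels back to the given chain. If it meets an exit, the value is known. Otherwise it calls the algorithm recursively on the given chain with accuracy $R_i\delta$, and subtracts the offsets. The errors accumulated along the labels are at most $\delta\sum_lR_l^{-1}$, so the guide has accuracy $B$.

The lengths satisfy $N_i\le CR_i^8N_{i+1}^{3/4}$. Since $\frac34\cdot\frac65<1$, we get $N_i\le R_i^\nu$ for an absolute constant $\nu$.

Thus $\Gamma_0$ has bounded length and width $O(\delta)$. Truncate it after a sufficiently large fixed number of steps, and evaluate it by nested Monte Carlo with a fixed number of samples per step. This gives an error of at most $\delta/2$ with probability $0.9$, and uses a bounded number $n_0\ge3$ of steps of $\Gamma_0$.

Suppose $n_i$ steps of $\Gamma_i$ are needed. Generate each of them with failure probability $1/(n_iR_i)$, including failures of the guide. By Lemma 6.3(iii), we may take

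$$n_{i+1}\le n_i(R_i\log n_i)^C\tag{6.13}$$

as a bound for both the steps of $\Gamma_{i+1}$ and the recursive calls at this level. Since $R_{i+1}=R_i^{6/5}$, induction gives $n_i\le R_i^{C}$ with a larger constant. The total failure probability is below $1/3$.

None of these constants depends on $c_0$. The trivial recursive calls and the steps of the given chain cost at most $\Lambda^C$. Hence the total cost is at most

$$\Lambda^C+\sum_iR_i^C(\Lambda/R_i)^{c_0},$$

which is at most $\Lambda^{c_0}$ if $c_0$ is large enough. □

PROPOSITION 6.5. *The number $\tilde q_t(x,j)$ can be computed to within $\delta/2$, with probability at least $0.8$, using at most $R_i^C$ executions of steps (a) and (b) at level $i$, for each $i$, and further cost $R_I^C$.*

PROOF. The *value* of an open node is the conditional expectation of $Y$, given the history of the node up to the end of step (b). For a node open at level $i$ it lies in $J_i$. Call a triple $(t,x,j)$ a *position*.

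For $i=I,\dots,0$ we construct a barrier chain $\Gamma_i$ of width $5B_i$ and length $N_i$, whose states carry known offsets $h$, with two properties:

1. Each terminal state of unknown value represents a node open at level $i$. Its value is the value of the node minus $h$, and its interval is contained in $J_i-h$.
2. For each position we can generate a starting state with $|h+v-\tilde q_t(x,j)|\le\delta_i$.

To begin, regard positions with $t<T$ as nodes open at level $I+1$. Let $\Gamma_{I+1}$ consist of one terminal state for each position, with offset $0$, interval $[0,1]$ and value $\tilde q_t(x,j)$. Put $\delta_{I+1}=0$.

Given $\Gamma_{i+1}$, we extend it to a chain $\Gamma^*$. Each open terminal state, with offset $h$, keeps its interval and receives $r=0$ and a further step. This step performs (c) at level $i+1$, or draws $X_{t+1}$ if $i=I$. Unless the look-ahead has ended, it then performs (a) and (b) at level $i$. The new state has offset $h$, and there are three possibilities.

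- The look-ahead has ended. The state is terminal with known value $G_{i+1}-h$.
- The node is open at level $i$. The state is terminal with interval $J_i-h$, and its value is that of the node minus $h$.
- The outcome has the form $Y=[\tilde q(\text{position})]_J$ for a known interval $J$. We generate a starting state of $\Gamma_{i+1}$ for that position, say with offset $h'$. The new state has interval $J-h$ and $r=h'-h$, and it leads to that starting state.

For $i=I$, the chain $\Gamma^*$ has width $1$ and length $2T$, and it represents $\tilde q$ exactly. For $i<I$, it has width $9B_{i+1}$ and length at most $6N_{i+1}/p_{i+1}$.

Let $\delta^*$ be the largest error of $\Gamma^*$ at starting states. Values are $1$-Lipschitz functions of terminal values in the supremum norm. Hence, for $i<I$,

$$\delta^*\le\delta_{i+1}+(1-p_{i+1})\delta^*,\qquad\text{that is,}\qquad\delta^*\le\delta_{i+1}/p_{i+1}.$$

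Replace the unknown terminal values of $\Gamma^*$ by the midpoints of their intervals, and apply Proposition 6.4 with accuracy $B_i$. This is a guide of accuracy $5B_i$ for $\Gamma^*$. Now let $\Gamma_i$ be the result of Lemma 6.3 with $\eta=\delta R_i^{-160}$, adding up the offsets. Properties 1 and 2 hold with $\delta_i=\delta^*+\delta R_i^{-160}$. Consequently,

$$\frac{\delta_0}{p_0}\le\delta\sum_iR_i^{-160}\prod_{l\le i}R_l^{26}\le\delta\sum_iR_i^{-4}\le\frac\delta8 .$$

The lengths satisfy $N_i\le R_i^CN_{i+1}^{3/4}$, with $N_{I+1}$ read as $T\le R_I$. As before, $N_i\le R_i^\nu$ for an absolute $\nu$.

The guide, and hence a step of $\Gamma_i$, therefore needs only $(R_i\log(3/\gamma))^C$ steps of $\Gamma^*$. Each step of $\Gamma^*$ needs a bounded number of steps or starting states of $\Gamma_{i+1}$, and at most one execution of (a) and (b) at level $i$.

Finally, extend the open terminal states of $\Gamma_0$ by step (c) at level $0$. A node which branches now leads to two starting states of $\Gamma_0$. The median is $1$-Lipschitz in the supremum norm, so this recursion represents $\tilde q$ with error at most $\delta_0/p_0$.

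Stop it after $\nu_1$ branchings, and cut each passage through $\Gamma_0$ after $\nu_2$ steps, substituting any point of the current interval. The additional error is at most

$$CB_0\bigl((1-p_0)^{\nu_1}+(\nu_1+1)N_0/\nu_2\bigr).$$

The numbers $B_0/\delta$, $N_0$ and $1/p_0$ are bounded by absolute constants. So absolute choices of $\nu_1$ and $\nu_2$ make this error at most $\delta/8$.

What remains is a recursion of bounded depth whose values are $O(\delta)$ after subtraction of the offsets. Nested Monte Carlo evaluates it to within $\delta/4$, with probability $0.9$, from a bounded number of steps of $\Gamma_0$. The count (6.13) applies again and completes the proof. □

PROOF OF THEOREM 4.1. For a query with parameters $(\beta,\delta,w)$, put

$$\Lambda=\frac{T^3}{\beta\delta(w+1)} .$$

A nontrivial query has $\beta<T$, $\delta<1$ and $w+1\le T$, so $\Lambda\ge T/\delta>2$. Each query that it makes at level $i$ has parameter at most $\Lambda/R_i$. The recursion of Section 3 therefore terminates, and Lemma 6.2 assigns a majorant to every triple. This holds for the payoffs $f_t$ and $1-f_t$ simultaneously.

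We show by induction that a nontrivial query can be answered with probability at least $2/3$ at cost $\Lambda^{c}$.

By Lemma 6.2, it suffices to compute $\tilde q_t(x,j)$ to within $\delta/2$. By Proposition 6.5, this takes at most $R_i^C$ queries at level $i$. Repeat each of them $C\log R_i$ times and take the median, so that some query at level $i$ fails with probability at most $1/R_i$. The answer is then correct with probability at least $2/3$.

The trivial queries and the remaining work cost at most $R_I^C$, which is at most $\Lambda^C$ with a larger constant. Thus the total cost is at most

$$\Lambda^C+\sum_iR_i^C(\Lambda/R_i)^{c}.$$

Here $C$ does not depend on $c$. Since $\Lambda>2$ and $\sum_iR_i^{-1}<1/2$, the cost is at most $\Lambda^c$ for $c\ge C+1$.

Now take $w=0$ and $\beta=\delta=\varepsilon/2$. Since $A_t(x,j)\le q_t(x,j)+\beta$, (3.1) gives $|\hat q-q_t(x,j)|\le\varepsilon$. Moreover $\Lambda=4T^3/\varepsilon^2$. Taking a median of independent runs and enlarging $c$ completes the proof. □

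PROOF OF COROLLARY 4.2. For (i), estimate each $q_0(x_0,j)$, $j\le k$, to within $\varepsilon/T$ with failure probability $\gamma/T$, and add the estimates.

For (ii), suppose that $j\ge1$ rights remain at date $t$. Compute $\hat q\in[0,1]$ whose mean absolute error as an estimate of $q_t(X_t,j)$ is at most $\varepsilon/T$. Exercise if $f_t(X_t)>\hat q$.

A wrong decision lowers the payoff plus the optimal continuation value by $|f_t(X_t)-q_t(X_t,j)|\le|\hat q-q_t(X_t,j)|$. The expected loss of the rule is the sum of the expectations of these amounts, which is at most $\varepsilon$. □

PROOF OF THEOREM 5.1. We first remove the constraint $y_t\in K$ by subtracting $3T\operatorname{dist}(y,K)$ from each $h_t$.

Given any control, put $y'_0=y_0$ and $y'_t=[y'_{t-1}-u_t]_K$. The control $u'_t=y'_{t-1}-y'_t$ lies between $0$ and $u_t$, so it is allowed. By induction, $|y_t'-y_t|\le d:=\max_s\operatorname{dist}(y_s,K)$. Passing to $u'$ loses at most $3Td$, which does not exceed the penalty. So the optimal value is unchanged, and almost optimal controls can be converted as they are produced. The new $h_t$ are concave and $(3T+1)$-Lipschitz.

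Next restrict $u_t$ to the grid $\underline u_t+\Delta\mathbb N_0$. Rounding down loses at most $CT^3\Delta$, so $\Delta=\varepsilon/(CT^3)$ suffices. Put

$$n=\lceil2/\Delta\rceil,\qquad k=nT,\qquad\lambda=T(3T+1)\Delta .$$

We construct a multiple stopping problem with $k$ rights. Let $\theta$ be uniform on $\{1,\dots,T\}$ and independent of $X$. For each $t\le\theta$, reveal $X_t$ and offer, on consecutive exercise dates, the payoffs

$$\lambda+\frac{g_t(X_t,\underline u_t+i\Delta)-g_t(X_t,\underline u_t+(i-1)\Delta)}{\mathbf P\{\theta\ge t\}},\qquad1\le i\le(\overline u_t-\underline u_t)/\Delta .$$

Pad this batch with zero payoffs to length $n$. Then reveal whether $\theta=t$.

Each right used corresponds to one grid step of the control. So with $j$ rights left, the stock is $y_t(j)=y_0-\sum_{s\le t}\underline u_s-(k-j)\Delta$. If $\theta=t$, offer the payoffs

$$\lambda+T\bigl[h_t(X_t,y_t(i))-h_t(X_t,y_t(i-1))\bigr],\qquad1\le i\le k,$$

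followed by zeros. There are at most $2k$ dates, and all payoffs lie in $[0,2\lambda]$. The process is Markov once $\sum_s\underline u_s$ and the position in the schedule are added to the state.

By concavity, each batch is nonincreasing. It is therefore optimal to accept an initial segment of each batch, to ignore the padding, and to use all remaining rights in the last batch. Averaging over $\theta$ shows that the stopping value equals the value of the grid problem plus

$$\lambda k-\mathbf E\sum_t\bigl[g_t(X_t,\underline u_t)+h_t(X_t,y_t(0))\bigr].$$

This correction does not depend on the control. It is the mean of a variable bounded by a power of $T$, so plain Monte Carlo estimates it. Corollary 4.2(i), applied after division by $2\lambda$, gives the value.

The rule of Corollary 4.2(ii) never accepts a zero payoff. Run it as if $\theta=T$, and set $u_t=\underline u_t+\Delta\cdot(\text{number of offers accepted in batch }t)$. The reward of this control, plus the correction, is in expectation at least the payoff of the rule. Hence the control is almost optimal. □
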